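# The wobbling φ⁴ kink radiates solitons: failure of uniform dispersive decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an odd perturbation of size $\varepsilon$ of the $\phi^4$ kink that excites the internal mode. We prove that the radiation keeps amplitude $\gtrsim\varepsilon^2$ up to times of order $\varepsilon^{-5}$, however smooth and localized the perturbation is. Hence no bound $\|\phi(t)-K\|_{L^\infty}\le Ct^{-\alpha}$ with $\alpha>2/5$ holds uniformly near the kink $K$, and the time scale $\varepsilon^{-4}$ in the estimates of Delort and Masmoudi is optimal. The reason is that the envelope of the radiation converges to a solution of the focusing cubic Schrödinger equation with an explicit initial datum, and this datum has infinitely many Zakharov–Shabat eigenvalues.

## 1. Introduction

The equation $\phi_{tt}-\phi_{xx}=2\phi(1-\phi^2)$ has the kink $K=\tanh x$. The perturbation $u=\phi-K$ solves
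$$u_{tt}+Lu=\mathcal N:=-6Ku^2-2u^3,\qquad L=-\partial_x^2+4-6\operatorname{sech}^2x. \tag{1.1}$$
On odd functions, $L$ has continuous spectrum $[4,\infty)$ and one eigenfunction, the internal mode $Y=\operatorname{sech}x\tanh x$, with $LY=3Y$ and $\|Y\|_2^2=2/3$. We take odd data of size $\varepsilon$ and write $u=z(t)Y+v$ with $v\perp Y$.

### Known results

Kowalczyk, Martel and Muñoz [KMM] proved local asymptotic stability. We use their result in the following form: for odd data of small size $\varepsilon$ in $H^1\times L^2$, and every $R>0$,
$$\sup_t\|(u,u_t)\|_{H^1\times L^2}\lesssim\varepsilon,\qquad \int_0^\infty\!\!\int_{|x|<R}(v^2+v_x^2)\,dx\,dt\lesssim_R\varepsilon^2. \tag{1.2}$$
The recent extension to moving kinks in nearby models [CLY] is also local in space.

The best estimate on the whole line is due to Delort and Masmoudi [DM, §2.1]. For smooth localized odd data and any $\theta'\in(0,1/2)$, $\delta\in(0,1)$,
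$$\|v(t)\|_\infty\lesssim t^{-1/2}(\varepsilon^2\sqrt t)^{\theta'}\qquad\text{for }1\le t\le\varepsilon^{-4+\delta}. \tag{1.3}$$
Lührmann and Schlag [LS, §1.2] suggested that the obstruction at later times could be a logarithmic slow-down.

Chen, Diebou, Kairzhan and Pusateri [CDKP] treated equations whose nonlinearity is quartic at spatial infinity. These include potentials obtained by modifying the $\phi^4$ potential in an arbitrarily small neighbourhood of the vacua. They proved $\|v(t)\|_\infty\lesssim t^{-1/2}\log(2+\varepsilon^2t)$ for all $t\ge\varepsilon^{-2}$.

It has been open whether the time restriction in (1.3) is technical, that is, whether the $\phi^4$ kink obeys such a bound for all time, perhaps with a logarithmic or small polynomial loss. We show that it does not.

### New results

Fix a real odd pair $(u_0,u_1)\in H^1\times L^2$ with
$$Z_0:=\tfrac34\int\big(u_0+iu_1/\sqrt3\big)Y\,dx\ne0,$$
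and let $u$ solve (1.1) with data $\varepsilon(u_0,u_1)$. The pair may be $(Y,0)$, or smooth and compactly supported.

**Theorem 1.** *There is $c_0>0$, depending on $(u_0,u_1)$, such that for $0<\varepsilon\le c_0$ and $c_0^{-1}\varepsilon^{-2}\le t\le c_0\varepsilon^{-5}$,*
$$\sup\big\{|u(t',x)|:\ t\le t'\le t+1,\ x\ge\tfrac34t'\big\}\ \ge\ c_0\,\varepsilon^2 .$$

**Corollary.** *For every $\alpha>2/5$,*
$$\sup_{t\ge1}t^\alpha\|u(t)\|_\infty\gtrsim\varepsilon^{2-5\alpha}\longrightarrow\infty\quad\text{as }\varepsilon\to0,$$
*and the same holds for $v$. The bound in (1.3) fails on $[1,T_\varepsilon]$ whenever $\varepsilon^4T_\varepsilon\to\infty$.*

To deduce this, note that $zY$ is exponentially small for $x\ge3t/4$. Then take $t=c_0\varepsilon^{-5}$ for the first claim and $t=\min(T_\varepsilon-1,c_0\varepsilon^{-5})$ for the second.

The corollary concerns bounds that are uniform for small data, as all the bounds above are. We do not determine the behaviour as $t\to\infty$ for fixed $\varepsilon$, and we do not claim that the exponent $5$ is optimal.

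The second theorem describes the mechanism. Put
$$\mu=\varepsilon^2,\quad \lambda=\sqrt3,\quad \Omega=2\sqrt3,\quad k=2\sqrt2,\quad c=k/\Omega\approx0.816,\quad\omega(\xi)=\sqrt{4+\xi^2},$$
so that $\omega(k)=\Omega$ and $\omega'(k)=c$. Write $D=-i\partial$ and $\omega=\omega(D)$. Let $\chi_0$ be smooth, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$, and let $P=\chi_0(D-k)$. Define the rescaling
$$\mathcal Sf(\tau,y)=6\mu^{-1}e^{-i(kx-\Omega t)}f(t,x),\qquad y=\mu(x-ct),\quad\tau=2\mu^2t/\Omega^3 .$$
The envelope of the radiation is $q_\varepsilon=\mathcal SP\,\frac12(u+i\omega^{-1}u_t)$. We write $q_\varepsilon[t]$ for this function of $y$ at time $t$. By (1.2) it is bounded in $L^2$.

**Theorem 2.** *With the constants $b\ne0$ and $\kappa>0$ of Section 3, let*
$$q_*(y)=6bZ_0^2\,(1+|y|/y_0)^{-1+i\kappa}\,\mathbf 1_{y<0},\qquad y_0=(12|b|^2|Z_0|^2)^{-1}.$$

*(a) If $\varepsilon^2t_\varepsilon\to\infty$ and $\varepsilon^4t_\varepsilon\to0$, then $q_\varepsilon[t_\varepsilon]\rightharpoonup q_*$ in $L^2$.*

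*(b) For each $\tau>0$, $q_\varepsilon(\tau)$ converges weakly in $L^2$ to the value at time $\tau$ of the $L^2$ solution [T] of*
$$iq_\tau+q_{yy}+2|q|^2q=0,\qquad q(0)=q_*. \tag{1.4}$$

*(c) The Zakharov–Shabat operator with potential $q_*$ has infinitely many eigenvalues.*

Such eigenvalues are the solitons of (1.4) [ZS]. Smallness in a weighted norm is generally expected to exclude small solitons from the radiation [G, §2.1]. Here the internal mode creates them.

### Method

We start from the key idea of [CDKP], which builds on [LP]. They isolate the resonant "bad" component of the radiation, forced by the square of the internal amplitude, and describe it through the damping law and logarithmic phase of that amplitude. Working on dyadic time intervals, they show that this component is perturbative for a quartic nonlinearity.

We compute the large-scale limit of the same component, which is $q_*$, and use it as a *large* initial datum for (1.4). We then show that the Zakharov–Shabat coefficient is almost conserved by the $\phi^4$ flow over many time units of (1.4).

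The amplitude equation was derived formally in [MM, BO]. For the Schrödinger approximation of Klein–Gordon equations at low regularity see [HH], and for the use of scattering data in non-integrable perturbations see [DZ].

**Notation.** We write $\langle f,g\rangle=\int f\bar g$, $f^+=f$ and $f^-=\bar f$. The cutoff $\chi$ is smooth and nondecreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Implicit constants never depend on $\varepsilon$, which is always small.

## 2. The Zakharov–Shabat coefficient

Fix $\zeta\in\mathbb C$ with $\zeta_1=\operatorname{Re}\zeta>0$. For $p\in L^2(\mathbb R)$ define $m,n$ by
$$\begin{aligned}m_1'&=pm_2,& m_2'&=-\zeta m_2-\bar pm_1,& m(-\infty)&=(1,0),\\ n_1'&=\zeta n_1+pn_2,& n_2'&=-\bar pn_1,& n(+\infty)&=(0,1).\end{aligned}$$
The first system is the Volterra system $m_2=-(\partial+\zeta)^{-1}(\bar pm_1)$, $m_1=1+\int_{-\infty}^ypm_2$. It is solved by contraction on finitely many intervals where $p$ has small $L^2$ norm. This shows that $m\in L^\infty$ and $m_2\in H^1$ depend continuously on $p$, and that every solution bounded near $-\infty$ is a multiple of $m$. The same applies to $n$ and $n_1$, with $+\infty$ in place of $-\infty$.

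Since $(|m|^2)'=-2\zeta_1|m_2|^2$ and $(|n|^2)'=2\zeta_1|n_1|^2$, we have $|m|,|n|\le1$. The Wronskian
$$a(p)=a(\zeta;p)=m_1n_2-m_2n_1=m_1(+\infty)=n_2(-\infty)$$
is constant. It vanishes exactly when $i\zeta/2$ is a Zakharov–Shabat eigenvalue.

As in [HKV], we use the products $g=m_2n_2$, $h=m_1n_1$ and $\Gamma=m_1n_2+m_2n_1$. They satisfy
$$g'=-\zeta g-\bar p\Gamma,\qquad h'=\zeta h+p\Gamma,\qquad\Gamma'=2(pg-\bar ph),\qquad\Gamma(\pm\infty)=a. \tag{2.1}$$
Also $|g|\le|m_2|$, $|h|\le|n_1|$, $|\Gamma|\le1$, and $\|g\|_{H^1}+\|h\|_{H^1}\lesssim_\zeta\|p\|_2$.

**Lemma 3.**

1. *If $p\in C^1_\tau L^2$, then $\frac{d}{d\tau}a(p)=\int(gp_\tau+h\bar p_\tau)$.*
2. *If $p\in H^2$ and $X=p''+2|p|^2p$, then $\int(gX-h\bar X)=0$.*
3. *If $p_j\rightharpoonup p$ in $L^2$, then $\limsup|a(p_j)|\le|a(p)|$.*
4. *If $\|p\|_\infty<\zeta_1/2$, then $|a(p)|\ge\exp(-2\|p\|_2^2/\zeta_1)$.*

*Proof.* 1. Let $\tilde n$ belong to a second potential $\tilde p$. Integrating the derivative of $m_1\tilde n_2-m_2\tilde n_1$ gives
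$$a(p)-a(\tilde p)=\int(p-\tilde p)m_2\tilde n_2+\overline{(p-\tilde p)}\,m_1\tilde n_1 .$$
The claim follows by continuity.

2. Integrate by parts twice. By (2.1), the resulting integrand is
$$pg''-\bar ph''+2|p|^2(pg-\bar ph)=\big(\tfrac12\zeta^2\Gamma-|p|^2\Gamma\big)',$$
whose integral is zero.

3. The Jost solutions $m^{(j)}$ are bounded in $H^1_{\rm loc}$. A subsequence converges locally uniformly to a solution for $p$ that is bounded by $1$. This limit is $c'm$ with $|c'|\le1$. Now use $|a(p_j)|\le|m^{(j)}(y)|$, and let $j\to\infty$ and then $y\to\infty$.

4. The ratio $r=m_2/m_1$ solves $r'=-\zeta r-\bar p-pr^2$. As long as $|r|\le1$,
$$|r(y)|\le2\int_{-\infty}^ye^{-\zeta_1(y-y')}|p(y')|\,dy'<1.$$
So this bound holds for all $y$, and $\|r\|_2\le2\|p\|_2/\zeta_1$. Finally $a=\exp\int pr$. ∎

## 3. The constants and the eigenvalues

Let $f=KY^2$ and
$$\Phi_0=(2K-3x)\operatorname{sech}^2x,\qquad\Phi_2=-6(L-12-i0)^{-1}f .$$
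Then $L\Phi_0=-12f$. The function $\Phi_2$ is odd, and $\Phi_2\sim be^{ikx}$ as $x\to+\infty$. This defines $b$. Put
$$\gamma=-12\int f(\Phi_0+\Phi_2)-6\int Y^4,\qquad\kappa=\frac{\operatorname{Re}\gamma}{\operatorname{Im}\gamma},\qquad\Lambda=\frac1{2|b|}.$$

**Lemma 4.** *We have $\operatorname{Im}\gamma=4k|b|^2$, $\ \Lambda^2=\sinh^2(\pi\sqrt2)/(6\pi^2)\approx30.5$, and $0<\kappa<\Lambda^2$.*

*Proof.* We have $\int Y^4=4/35$ and $\int xK^3\operatorname{sech}^4x=7/45$, so $\int f\Phi_0=-5/21$. Hence
$$\gamma=\tfrac{76}{35}+72R,\qquad R=\langle(L-12-i0)^{-1}f,f\rangle .$$
Multiply $(L-12)\Phi_2=-6f$ by $\bar\Phi_2$, take imaginary parts and integrate. This gives $k|b|^2=18\operatorname{Im}R$, so $\operatorname{Im}\gamma=4k|b|^2$.

The operator $L$ is reflectionless. Its normalized generalized eigenfunctions are
$$\frac{(\partial-2K)(\partial-K)e^{i\xi x}}{\sqrt{2\pi}\,(1-i\xi)(2-i\xi)} .$$
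Direct computation gives $\langle f,Y\rangle=\pi/16$ and $(\partial+K)(\partial+2K)f=f_1'$, where
$$f_1=\tfrac94\operatorname{sech}^4x-\tfrac52\operatorname{sech}^6x=\big(\tfrac52K^2-\tfrac14\big)\operatorname{sech}^4x .$$
Let $f_2=(1+\partial)^{-1}(2+\partial)^{-1}f_1'$. The spectral theorem gives
$$R=-\frac{\pi^2}{1536}+R_c,\qquad R_c=\frac i{2k}\iint e^{ik|x-x'|}f_2(x)f_2(x')\,dx\,dx' .$$

The function $f_2$ is the convolution of $f_1$ with the derivative of $(e^{-x}-e^{-2x})\mathbf 1_{x>0}$, and this derivative has $L^1$ norm $1/2$. Moreover
$$\|f_1\|_1=\int_{-1}^1(1-K^2)\big|\tfrac52K^2-\tfrac14\big|\,dK\le\frac13+\frac2{3\sqrt{10}}<0.55 .$$
Thus $72|R_c|\le72(0.275)^2/(2k)<1$. Since $\frac{76}{35}-\frac{3\pi^2}{64}=1.70\ldots$, we get $0<\operatorname{Re}\gamma<k$.

Next, $\int e^{i\xi x}\operatorname{sech}^2x\,dx=\pi\xi/\sinh(\pi\xi/2)$. For $\operatorname{sech}^4$ and $\operatorname{sech}^6$ this is multiplied by $(\xi^2+4)/6$ and $(\xi^2+4)(\xi^2+16)/120$ respectively. Therefore
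$$\operatorname{Im}R=\frac1{2k}\Big|\int f_2e^{ikx}\Big|^2=\frac{2\pi^2}{3k\sinh^2(\pi\sqrt2)} .$$
This gives the value of $\Lambda$. Finally $\kappa=\Lambda^2\operatorname{Re}\gamma/k$. ∎

**Proof of Theorem 2(c).** Define $0<\alpha<\beta$ by $\beta-\alpha=\kappa$ and $\alpha\beta=\Lambda^2$. For $y<0$ we have $|q_*|=\Lambda/(y_0-y)$. In the variable $X=\zeta(y_0-y)$, eliminating $m_2$ gives
$$X^2m_1''+(1-i\kappa-X)Xm_1'+\Lambda^2m_1=0 .$$
The substitution $m_1=X^{i\beta}\mathsf U$ turns this into Kummer's equation. Let $\mathsf U$ be Tricomi's solution and set
$$N(X)=X^{i\beta}\,\mathsf U\big(i\beta,\,1+i(\alpha+\beta),\,X\big).$$
As $X\to\infty$ in the right half-plane, $N=1+O(X^{-1})$ and $N'=O(X^{-2})$ [DLMF, 13.7.3]. So $m_1=N$, $m_2=\partial_ym_1/q_*$ is the Jost solution, and $a(\zeta;q_*)=N(\zeta y_0)$.

By the connection formula [DLMF, 13.2.42], as $X\to0$ in the right half-plane,
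$$X^{i\alpha}N(X)=\frac{\Gamma(-i(\alpha+\beta))}{\Gamma(-i\alpha)}X^{i(\alpha+\beta)}+\frac{\Gamma(i(\alpha+\beta))}{\Gamma(i\beta)}+O(|X|).$$
Here $\Gamma$ is Euler's function, with $|\Gamma(i\alpha)|^2=\pi/(\alpha\sinh\pi\alpha)$.

The sum of the two main terms is periodic in $\log X$, with real period $2\pi/(\alpha+\beta)$. It has one simple zero in each period, on the line $\arg X=-\vartheta$, where
$$\vartheta=\frac1{2(\alpha+\beta)}\log\frac{\beta\sinh\pi\beta}{\alpha\sinh\pi\alpha}>0 .$$
If $\vartheta<\pi/2$, Rouché's theorem gives infinitely many zeros of $N$ in the right half-plane.

The condition $\vartheta<\pi/2$ is equivalent to $\beta(1-e^{-2\pi\beta})<\alpha(e^{2\pi\alpha}-1)$. Since $\Lambda^2=\alpha^2+\alpha\kappa<\alpha^2+\alpha\Lambda^2$ and $\Lambda^2>9$, we have $\alpha>0.9$. Hence
$$\alpha^2(e^{2\pi\alpha}-1)>200>\Lambda^2=\alpha\beta,$$
and the condition holds. ∎

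From now on we fix $\zeta$ with $\zeta_1>0$ and $a(\zeta;q_*)=0$.

## 4. The equation near the vacuum

Consider a real solution of
$$(\partial_t^2+\omega^2)U+6U^2+2U^3=F,\qquad\sup_t\|(U,U_t)\|_{H^1\times L^2}\lesssim\varepsilon, \tag{4.1}$$
with $F\in C_tL^2$. For $F=0$ this is the equation for $\phi-1$. Put $w=\frac12(U+i\omega^{-1}U_t)$ and $G=U^2+\frac13U^3-\frac16F$. Then $U=w+\bar w$, and $(i\partial_t-\sigma\omega)w^\sigma=3\sigma\omega^{-1}G$ for $\sigma=\pm$.

We use Shatah's normal form [S], written in terms of the rapidity $\theta(\xi)=\operatorname{arsinh}(\xi/2)$. The operators $E_\rho=e^{i\rho\theta(D)}$ are unitary on Sobolev spaces and commute with complex conjugation. Set
$$|w|_*=\|w\|_\infty+\int\langle\rho\rangle^{-2}\|E_\rho w\|_\infty\,d\rho\ \lesssim\ \|w\|_{H^1}.$$
Define measures $\nu_\pm$ by
$$\int e^{i\rho\theta}\,d\nu_\sigma(\rho)=1+\frac9{1-2\sigma\cosh\theta}.$$
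Then $\nu_\sigma-\delta_0$ has a Schwartz density, $\nu_+(\mathbb R)=-8$ and $\nu_-(\mathbb R)=4$.

**Lemma 5.** *There is a quadratic expression $B=B(w)$ with $\|B\|_{H^1}\lesssim\varepsilon|w|_*$ such that $W=w+B$ solves*
$$(i\partial_t-\omega)W=\omega^{-1}\big[U^3-\tfrac12F+\mathcal T(G,w)\big], \tag{4.2}$$
$$\mathcal T(G,w)=\sum_\sigma\int E_\rho\big(G\,E_{-\sigma\rho}w^\sigma\big)\,d(\nu_\sigma-\delta_0)(\rho).$$

*Proof.* Write $\xi=\xi_1+\xi_2$, $\omega_j=\omega(\xi_j)$, $\theta_j=\theta(\xi_j)$ and $\Sigma=\sigma_1\omega_1+\sigma_2\omega_2$. Let $B=\sum B_{\sigma_1\sigma_2}(w^{\sigma_1},w^{\sigma_2})$, where $B_{\sigma_1\sigma_2}$ has symbol
$$\frac3{\omega(\xi)(\omega(\xi)-\Sigma)}=-\frac34\Big(1+\frac\Sigma{\omega(\xi)}\Big)\frac1{1+2\sigma_1\sigma_2\cosh(\theta_1-\sigma_1\sigma_2\theta_2)} .$$
The functions $1/(1\pm2\cosh\theta)$ are Schwartz. By Fourier inversion, $\omega B$ is a rapidly convergent superposition of terms $\omega(w_1w_2)$ and $(\omega w_1)w_2$, with $w_j=E_{\pm\rho}w^\pm$. This proves the bound.

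Apply $i\partial_t-\omega$ to $B$. The quadratic terms sum to $-3\omega^{-1}U^2$. The remaining terms are $\omega^{-1}$ applied to a sum over $\sigma$ of bilinear expressions in $(G,w^\sigma)$, with symbols
$$\sum_{\sigma_1}\frac{18\sigma_1}{\omega_1(\omega(\xi)-\sigma\omega_2-\sigma_1\omega_1)}=\frac{36}{(\omega(\xi)-\sigma\omega_2)^2-\omega_1^2}=\frac9{1-2\sigma\cosh(\theta(\xi)-\sigma\theta_2)} .$$
This sum is $\mathcal T(G,w)$. ∎

When $F=0$, the cubic part of the bracket in (4.2) is
$$\mathcal C(w)=\sum_{\sigma_1,\sigma_2,\sigma_3}\int E_\rho\big(w^{\sigma_1}w^{\sigma_2}E_{-\sigma_3\rho}w^{\sigma_3}\big)\,d\nu_{\sigma_3}(\rho).$$
On a time interval $I$, let $\|W\|_X=\|W\|_{L^\infty H^1}+\|(i\partial_t-\omega)W\|_{L^1H^1}$. By Duhamel's formula and Minkowski's inequality, linear and bilinear Lebesgue estimates for free waves extend to $X$.

**Lemma 6.** *There is $\delta_1>0$ such that, if $F=0$ and $|I|\le\delta_1\varepsilon^{-4}$, then*
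$$\|W\|_X\lesssim\varepsilon,\qquad\|(i\partial_t-\omega)W\|_{L^1H^1}\lesssim\varepsilon^3|I|^{1/2},$$
$$\|(i\partial_t-\omega)W-\omega^{-1}\mathcal C(W)\|_{L^1H^1}\lesssim\varepsilon^3 .$$

*Proof.* Lemma 5 gives $|w|_*\approx|W|_*$. The standard Strichartz estimate $\|e^{-it\omega}w_0\|_{L^4L^\infty}\lesssim\|w_0\|_{H^1}$ then gives $\big\||w|_*\big\|_{L^4_t}\lesssim\|W\|_X$.

The bracket in (4.2) is $O(\varepsilon|w|_*^2)$ in $L^2$. Hence $\|W\|_X\lesssim\varepsilon+\varepsilon|I|^{1/2}\|W\|_X^2$, and a continuity argument proves the first two bounds.

The bracket differs from $\mathcal C(W)$ by $\mathcal C(w)-\mathcal C(W)+\frac13\mathcal T(U^3,w)$. Placing the factor $B$ (or $w$, in the last term) in $L^2$ bounds this by $\varepsilon|w|_*^3$ in $L^2$. The time integral is $\lesssim\varepsilon^4|I|^{1/4}\lesssim\varepsilon^3$. ∎

Call $I=[t_1,t_2]$ **short** if $\varepsilon^{-1}\le t_1<t_2\le1.1\,t_1$ and $|I|\le\delta_1\varepsilon^{-4}$. We may assume $\delta_1\le1$. For such $I$, let $U_I$ solve the equation in (4.1) with $F=0$ and data $\chi(x-0.6t_1)(\phi-1,\phi_t)$ at time $t_1$.

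By (1.2) and conservation of energy, $U_I$ obeys the bound in (4.1), uniformly in $I$. By finite speed of propagation,
$$U_I=\phi-1=u+K-1\qquad\text{for }t\in I,\ x\ge0.7t. \tag{4.3}$$
Let $W_I$ be its normal form, and put $q_I=\mathcal SPW_I$. The operators $P$ and $P\omega^{-1}$ have Schwartz kernels, $\|B\|_2\lesssim\varepsilon^2$, and $\mathcal S$ multiplies $L^2$ norms by $6/\varepsilon$. Hence
$$\|q_\varepsilon[t]-q_I[t]\|_{L^2_y(x\ge0.8t)}\lesssim\varepsilon\qquad(t\in I). \tag{4.4}$$

## 5. The emitted wave: proof of Theorem 2(a)

Fix $s_0>0$ and put $s=\mu t$. In Steps 1–4 we work on $0\le s\le s_0$, and constants may depend on $s_0$. If $\Pi$ is the projection orthogonal to $Y$, then
$$\ddot z+3z=\tfrac32\langle\mathcal N,Y\rangle,\qquad v_{tt}+Lv=\Pi\mathcal N .$$
The function $U=\chi v$ solves (4.1) with
$$F=6\chi v\operatorname{sech}^2x-2\chi'v_x-\chi''v+\chi\Pi\mathcal N+6U^2+2U^3 .$$
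The nonlocalized terms cancel, so
$$|F|\lesssim\mathbf 1_{x\ge1}\,e^{-x}(|v|+|v_x|+\varepsilon^2). \tag{5.1}$$

**Step 1: a weighted bound.** Integration by parts gives
$$\frac d{dt}\int U_t\Big(\frac{U_x}x-\frac U{2x^2}\Big)=\int\Big(\frac{U_x^2}{x^2}-\frac{3U^2}{2x^4}\Big)+O\Big(\varepsilon^2\|x^{-2}U\|_2+\int|F|(|U|+|U_x|)\Big).$$
The main term is coercive, by Hardy's inequality $\int x^{-2}U_x^2\ge\frac94\int x^{-4}U^2$.

Integrate in time and use (5.1). For a large fixed $R$, the main term absorbs the part $x>R$ of $\int e^{-x}(v^2+v_x^2)$, and (1.2) controls the rest. Since $v$ is odd, we obtain
$$\int_0^{s_0/\mu}\|v\|_{\rm wt}^2\,dt\lesssim\varepsilon^2,\qquad\|v\|^2_{\rm wt}:=\int\langle x\rangle^{-4}(v^2+v_x^2). \tag{5.2}$$
Thus $\mu^{-1}\|v\|_{\rm wt}$ and $\mu^{-1}\|e^{x/2}F\|_2$ are bounded in $L^2_s(0,s_0)$.

**Step 2: weak limits near the kink.** Let $\mathcal A=\frac1{2\varepsilon}e^{i\lambda t}(z+i\dot z/\lambda)$. Then $z=2\varepsilon\operatorname{Re}(\mathcal Ae^{-i\lambda t})$ and
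$$\dot{\mathcal A}=\frac{3i\,e^{i\lambda t}}{4\lambda\varepsilon}\langle\mathcal N,Y\rangle=O(\varepsilon),\qquad\langle\mathcal N,Y\rangle=-6\langle f,Y\rangle z^2+O(\varepsilon^3+\varepsilon\|v\|_{\rm wt}).$$
Let $Z_\varepsilon(s)$ be the mean of $\mathcal A$ over $[t,t+2\pi/\lambda]$, so that $Z_\varepsilon=\mathcal A+O(\varepsilon)$. The mean of $e^{i\lambda t}z^2$ over this period is $O(\varepsilon^3)$. By (5.2), $Z_\varepsilon$ is therefore bounded in $H^1(0,s_0)$. Write
$$u=\varepsilon\,\mathfrak z\,Y+\mu r,\qquad\mathfrak z=Z_\varepsilon e^{-i\lambda t}+\bar Z_\varepsilon e^{i\lambda t}.$$
Then $\|r\|_{\rm wt}$ is bounded in $L^2_s$, and $\mu\|r\|_\infty\lesssim\varepsilon$.

Along a subsequence, $Z_\varepsilon\to Z$ uniformly, with $Z(0)=Z_0$, and $e^{ij\lambda t}r\rightharpoonup r_j$ for $j=0,2$. One integration by parts shows that
$$\int\varphi(s)\,\mathcal P(Z_\varepsilon,\bar Z_\varepsilon)\,e^{ij\lambda s/\mu}\,ds=O(\mu) \tag{5.3}$$
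for every test function $\varphi$, polynomial $\mathcal P$ and integer $j\ne0$.

Multiply (1.1) by $\mu^{-1}e^{ij\lambda t}$ for $j=0,2$, and pass to the limit in distributions. Using (5.3) and $\mu^{-1}\mathcal N=-6\mathfrak z^2f+O(\varepsilon+\varepsilon|r|)$, we get
$$Lr_0=-12|Z|^2f,\qquad(L-12)r_2=-6Z^2f .$$
Nonzero odd solutions of $Lr=0$ grow exponentially, so $r_0=|Z|^2\Phi_0$. For almost every $s$ we have $r_2\sim A_+(s)e^{ikx}+A_-(s)e^{-ikx}$ as $x\to+\infty$.

**Step 3: the wave is outgoing.** By (4.1), $\mu^{-1}e^{i\Omega t}F$ converges to $F_2=(-\partial_x^2-k^2)(\chi\Pi r_2)$ in distributions. By Step 1 the convergence also holds weakly in $L^2(e^x\,dx\,ds)$. Integration by parts gives $\int F_2e^{\mp ikx}\,dx=\mp2ikA_\pm$.

For $\varphi\in C_c^\infty(\mathbb R)$, let $\Psi_\pm=e^{i(\pm kx-\Omega t)}\varphi(\mu(x\mp ct))$. Taylor expansion of the symbols at $\pm k$ gives
$$\begin{gathered}\|\Psi_\pm\|_2\lesssim\varepsilon^{-1},\qquad\|\widehat{\Psi_\pm}\|_1\lesssim1,\qquad\|(i\partial_t-\omega)\Psi_\pm\|_2\lesssim\varepsilon^3,\\ \|(\omega^{-1}-\Omega^{-1})\Psi_\pm\|_2+\|(1-P)\Psi_+\|_2\lesssim\varepsilon.\end{gathered} \tag{5.4}$$
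In particular $E_\rho\omega^{-1}\Psi_\pm$ is uniformly bounded in $L^\infty$. So (4.2) yields
$$\frac d{dt}\langle W,\Psi_\pm\rangle=\frac i{2\Omega}\langle F,\Psi_\pm\rangle+O(\varepsilon^3+\varepsilon\|F\|_2).$$

The error integrates to $O(\varepsilon)$, and $\langle B,\Psi_\pm\rangle=O(\varepsilon)$. Also $\langle w,\Psi_\pm\rangle\to0$ at $t=0$, because $w(0)/\varepsilon$ is a fixed $L^2$ function and $\varepsilon\Psi_\pm(0)\rightharpoonup0$. Therefore
$$\tfrac12\langle U+iU_t/\Omega,\Psi_\pm\rangle\big|_{t=s_0/\mu}\longrightarrow\pm c\int_0^{s_0}A_\pm(s)\,\overline{\varphi(\mp cs)}\,ds. \tag{5.5}$$

If $\varphi$ is supported in $(0,cs_0)$, then $\Psi_-(s_0/\mu)$ is supported in $x<0$, where $U=0$. Hence $A_-=0$. A nonzero odd solution of $(L-12)r=0$ is a multiple of a real one, so it contains both exponentials. It follows that $r_2=Z^2\Phi_2$ and $A_+=bZ^2$.

**Step 4: the amplitude.** We have
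$$\varepsilon^{-3}\langle\mathcal N,Y\rangle=-6\varepsilon^{-1}\langle f,Y\rangle\mathfrak z^2-12\,\mathfrak z\langle r,f\rangle-2\mathfrak z^3\!\int Y^4+O\big(\varepsilon(1+\|r\|_{\rm wt}^2)\big).$$
Multiply the equation for $z$ by $\varepsilon^{-3}e^{i\lambda t}$ and pass to the limit in distributions. The first term disappears by (5.3). Moreover
$$e^{i\lambda t}\mathfrak z\,r\rightharpoonup Zr_0+\bar Zr_2=|Z|^2Z(\Phi_0+\Phi_2),\qquad e^{i\lambda t}\mathfrak z^3\rightharpoonup3|Z|^2Z .$$
This gives $-2i\lambda Z'=\frac32\gamma|Z|^2Z$. By Lemma 4, its solution satisfies
$$Z(s)^2=Z_0^2\,(1+cs/y_0)^{-1+i\kappa}.$$
So the limits do not depend on the subsequence. With the upper sign, the right side of (5.5) equals $\frac16\langle q_*,\varphi\rangle$.

**Step 5: transport.** Given $\varphi$, choose $s_0$ so that $\operatorname{supp}\varphi\subset[-s_0/10,s_0/10]$. For $t\ge s_0/\mu$, the function $\Psi_+$ is then supported in $x\ge0.7t$. Let $\mathcal I(t)=\frac12\langle u+iu_t/\Omega,\Psi_+\rangle$. By (5.5), $\mathcal I(s_0/\mu)\to\frac16\langle q_*,\varphi\rangle$. By (5.4), $\mathcal I(t)=\frac16\langle q_\varepsilon[t],\varphi\rangle+O(\varepsilon^2)$.

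Divide $[s_0/\mu,t_\varepsilon]$ into $O(|\log\varepsilon|)$ intervals $I=[t_1,1.1t_1]$, the last one possibly shorter. They are short. On each, $\mathcal I=\langle W_I,\Psi_+\rangle+O(\varepsilon)$ by (4.3). By Lemma 6 and (5.4), $\mathcal I$ changes on $I$ by $O(\varepsilon+\varepsilon^2t_1^{1/2}+\varepsilon^4t_1)$. The total change is
$$O\big(\varepsilon|\log\varepsilon|+\varepsilon^2t_\varepsilon^{1/2}+\varepsilon^4t_\varepsilon\big)\to0.\qquad∎$$

## 6. Almost conservation

Let $I$ be short, and put $Q=\mathcal SW_I$ and $q=q_I=\chi_0(\mu D)Q$. In this section all norms and Fourier multipliers refer to the variables $(\tau,y)$. The $\tau$-length of $I$ is at most $1$. Constants do not depend on $I$.

**Proposition 7.** *Let $\eta(y)=\chi(\varepsilon y+\ell)$ with $\ell\in\mathbb R$. Uniformly in $\ell$,*
$$\int_I\Big|\frac d{d\tau}a(\eta q)\Big|\,d\tau\lesssim\varepsilon+\int_I\int_{1\le\varepsilon y+\ell\le2}|q|^3\,dy\,d\tau .$$

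*Proof.* Put $p=\eta q$, and let $m,n,g,h,\Gamma$ belong to $p$.

**Step 1: dispersive bounds.** Let $A,A'$ be multipliers bounded by $1$. This includes translations. Lemma 6 and rescaling give
$$\|A(D)Q\|_{L^\infty L^2\cap L^4L^\infty}\lesssim1. \tag{6.1}$$
So the $L^r_{\tau,y}$ norms are bounded for $2\le r\le6$.

Suppose that $1\le M\lesssim1/\mu$, that $A$ is supported in $|\xi|\ge M$, and that $A'$ is supported in $|\xi|\le M/2$. Then
$$\|A(D)Q\cdot A'(D)Q\|_{L^2_{\tau,y}}+\|A(D)Q\|_{L^\infty_yL^2_\tau}\lesssim M^{-1/2}. \tag{6.2}$$
These are the standard bilinear and local smoothing estimates. To check them, note that free waves now have the form $e^{-i\tau\varpi(D)}Q_0$, with
$$\varpi(\xi)=\frac{\Omega^3}{2\mu^2}\big(\omega(k+\mu\xi)-\Omega-c\mu\xi\big).$$
This symbol is strictly convex. For $\xi\in\operatorname{supp}A$ and $\xi'\in\operatorname{supp}A'$, both $|\varpi'(\xi)-\varpi'(\xi')|$ and $|\varpi'(\xi)|$ are $\gtrsim M$. Apply Plancherel's theorem after the changes of variables $(\xi,\xi')\mapsto(\xi+\xi',\varpi(\xi)+\varpi(\xi'))$ and $\xi\mapsto\varpi(\xi)$, which are at most two-to-one. Then extend to $X$.

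**Step 2: admissible functions.** Call $\psi(\tau,y)$ *admissible* if $\|\psi\|_{L^\infty H^1}\lesssim1$ and
$$\|\psi\,A(D)Q\|_{L^2_{\tau,y}}\lesssim M^{-1/2}\qquad\text{whenever }|A|\le\mathbf 1_{|\xi|\ge M},\ \ 1\le M\lesssim1/\mu. \tag{6.3}$$
A dyadic decomposition then gives
$$\|\psi\,A(D)Q\|_{L^2_{\tau,y}}\lesssim\sum_{M\lesssim1/\mu}\mu M^{1/2}\lesssim\varepsilon\qquad\text{if }|A(\xi)|\le\min(1,\mu|\xi|). \tag{6.4}$$

We claim that $g$ and $h$ are admissible. Split $q=q_l+q_h$ at frequency $M/2$, and let $r=(\partial+\zeta)^{-1}\bar q_h$. By Cauchy–Schwarz in frequency, $\|r\|_\infty\lesssim M^{-1/2}$. The equations for $m$ give
$$(\partial+\zeta)(m_2+r\eta m_1)=-\eta\bar q_lm_1+r(\eta'm_1+\eta pm_2).$$
Hence
$$|g|\le|m_2|\lesssim e^{-\zeta_1|\cdot|}*|q_l|+M^{-1/2}.$$
Now (6.3) follows from (6.1), (6.2) and Minkowski's inequality. The argument for $h$ is the same, with $n_1$ in place of $m_2$. The functions $\eta g$ and $\eta\bar h$ are then admissible as well.

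**Step 3: the equation for $q$.** Let $\varpi_3(\xi)=(\varpi(\xi)-\xi^2)\chi_0(\mu\xi/2)$. This is $\mu\xi^3$ times a fixed smooth compactly supported function of $\mu\xi$. We claim that
$$iq_\tau+q_{yy}+2|q|^2q=\varpi_3(D)q+\mathcal E,\qquad\int_I\Big|\int\mathcal E\psi\,dy\Big|\,d\tau\lesssim\varepsilon \tag{6.5}$$
for every admissible $\psi$.

By Lemma 6, $(i\partial_\tau-\varpi(D))q$ equals, up to $O(\varepsilon^2)$ in $L^1L^2$,
$$\frac16\sum_{\sigma_1,\sigma_2,\sigma_3}\int A_\rho(D)\Big[e^{i(\sigma_1+\sigma_2+\sigma_3-1)(kx-\Omega t)}\,Q^{\sigma_1}Q^{\sigma_2}\big(A'_\rho(D)Q\big)^{\sigma_3}\Big]d\nu_{\sigma_3}(\rho).$$
Here, with $\tilde\theta(\xi)=\theta(k+\mu\xi)-\theta(k)$,
$$A_\rho=\frac{\Omega\,\chi_0(\mu\xi)}{\omega(k+\mu\xi)}e^{i\rho\tilde\theta},\qquad A'_\rho=e^{-i\sigma_3\rho\tilde\theta}.$$
The symbols $A_\rho-1$, $A'_\rho-1$ and $\chi_0(\mu\xi)-1$ are all $O(\langle\rho\rangle\min(1,\mu|\xi|))$. Pair with $\psi$ and make three replacements.

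- Replace $A_\rho$ by $1$. Moving $A_\rho-1$ onto $\psi$ and using (6.1) shows that the error is $O(\mu\langle\rho\rangle)$.
- Replace each factor $Q$ or $A'_\rho(D)Q$ by $q$. Use (6.4) for $\psi$ times the difference, and $L^4_{\tau,y}$ for the other two factors. The error is $O(\varepsilon\langle\rho\rangle)$.
- Discard the terms with $\sigma_1+\sigma_2+\sigma_3\ne1$. They now have frequency at least $(2k-3)/\mu$. Since $\psi\in L^\infty H^1$, the error is $O(\mu)$.

What remains is $\frac16\big(2\nu_+(\mathbb R)+\nu_-(\mathbb R)\big)|q|^2q=-2|q|^2q$. This proves (6.5).

**Step 4: the derivative of $a$.** By (6.5), $ip_\tau+p_{yy}+2|p|^2p=\mathcal F$, where
$$\mathcal F=\eta\,\varpi_3(D)q+\eta\mathcal E+(2\eta'q_y+\eta''q)+2(\eta^3-\eta)|q|^2q .$$
Parts 1 and 2 of Lemma 3 give $\frac d{d\tau}a(p)=-i\int(g\mathcal F-h\bar{\mathcal F})$.

The second term of $\mathcal F$ contributes $O(\varepsilon)$ by Steps 2 and 3. The third contributes $O(\varepsilon)$ after one integration by parts. The fourth gives the integral in the statement, since $|g|,|h|\le1$.

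**Step 5: the first term of $\mathcal F$.** Let $\Theta(\xi)=\varpi_3(\xi)/(\zeta-i\xi)$ and $H=\eta^2\Gamma$. By (2.1),
$$(\zeta+\partial)(\eta g)=-H\bar q+\eta'g,\qquad(\zeta-\partial)(\eta h)=-Hq-\eta'h .$$
Since $\varpi_3$ is real, it follows that
$$\int\eta g\,\varpi_3(D)q-\eta h\,\overline{\varpi_3(D)q}=\big\langle[\Theta(D),H]q,q\big\rangle+\int\eta'g\,\Theta(D)q+\int\bar q\,\Theta(D)(\eta'h).$$
As $|\Theta(\xi)|\lesssim\langle\xi\rangle$ and $\|\eta'g\|_{H^1}+\|\eta'h\|_{H^1}\lesssim\varepsilon$, the last two integrals are $O(\varepsilon)$.

Decompose $\Theta=\sum\Theta_M$ smoothly over dyadic $1\le M\lesssim1/\mu$. Here $\Theta_1$ is supported in $|\xi|\le4$, and $\Theta_M$ in $M\le|\xi|\le4M$ for $M\ge2$. The piece $M=1$ contributes $O(\mu)$.

Since $|\partial_\xi^j\Theta_M|\lesssim\mu M^{2-j}$, the kernel $k_M$ of $\Theta_M(D)$ satisfies $\int|y\,k_M(y)|\,dy\lesssim\mu M$. Writing differences of $H$ as integrals of $H'$ gives, for any $q_1,q_2$,
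$$\int_I\big|\langle[\Theta_M(D),H]q_1,q_2\rangle\big|\,d\tau\lesssim\mu M\sup_{y_1,y_2}\int_I\!\int|H'|\,|q_1(\cdot+y_1)|\,|q_2(\cdot+y_2)| .$$
By (2.1), $|H'|\lesssim\varepsilon+|q|(|g|+|h|)$.

Split both copies of $q$ at frequency $M$. The term with two low-frequency factors vanishes. In the other terms, use (6.3) for $g$ or $h$ times a high-frequency factor, and (6.1) for the rest. The total is
$$\lesssim\sum_{M\lesssim1/\mu}\mu M(\varepsilon+M^{-1/2})\lesssim\varepsilon.\qquad∎$$

## 7. Proofs of Theorem 1 and Theorem 2(b)

**Proof of Theorem 1.** Let $\mathcal M(t)$ be the supremum in the statement. If the theorem fails, there are sequences $\varepsilon\to0$ and $T=T_\varepsilon$ with
$$\varepsilon^2T\to\infty,\qquad\varepsilon^5T\to0,\qquad\varepsilon^{-2}\mathcal M(T)\to0 .$$
We first show that, along a subsequence,
$$\sup_{x\ge0.8T}\big|q_\varepsilon[T]\big|\gtrsim1. \tag{7.1}$$
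If $\varepsilon^4T\to0$ along a subsequence, this follows from Theorem 2(a), since $q_*\ne0$ on $[-1,0]$. So assume $\varepsilon^4T\gtrsim1$, and put
$$\delta=(\varepsilon^5T)^{1/3},\qquad\Delta=\delta\varepsilon^{-4},\qquad t_0=100\Delta .$$
Then $\varepsilon^{1/3}\lesssim\delta\to0$. Hence $t_0<T$, and Theorem 2(a) applies at time $t_0$. Divide $[t_0,T]$ into $J\le T/\Delta=\delta^2/\varepsilon$ intervals $I$ of length at most $\Delta$. They are short.

By (6.1), $\sum_I\int_I\int|q_I|^3\lesssim J$. The strips $1\le\varepsilon y+\ell\le2$, for integers $3\le\ell\le\delta/\varepsilon$, do not overlap. For one such $\ell$ we therefore have
$$\sum_I\int_I\int_{1\le\varepsilon y+\ell\le2}|q_I|^3\lesssim\frac{J\varepsilon}\delta\le\delta .$$
Let $\eta=\chi(\varepsilon y+\ell)$. It equals $1$ for $y\ge-1/\varepsilon$. For $t\ge t_0$ it is supported in $x\ge ct-\Delta\ge0.8t$.

By Lemma 3(1), $a$ is Lipschitz on bounded subsets of $L^2$. So (4.4) gives $a(\eta q_\varepsilon[t])=a(\eta q_I[t])+O(\varepsilon)$ for $t\in I$. Summing Proposition 7 over the intervals yields
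$$\big|a(\eta q_\varepsilon[T])-a(\eta q_\varepsilon[t_0])\big|\lesssim J\varepsilon+\delta\to0 .$$
Since $\eta q_\varepsilon[t_0]\rightharpoonup q_*$ and $a(q_*)=0$, Lemma 3(3) gives $a(\eta q_\varepsilon[t_0])\to0$. Hence $a(\eta q_\varepsilon[T])\to0$. The $L^2$ norms are bounded, so Lemma 3(4) forces $\|\eta q_\varepsilon[T]\|_\infty\ge\zeta_1/2$. This proves (7.1).

By (7.1), there is $x_0\ge0.8T$ with
$$|Pu(T,x_0)|+|P\omega^{-1}u_t(T,x_0)|\gtrsim\varepsilon^2 .$$
The kernels of $P$ and $P\omega^{-1}$ are Schwartz, and $u$ is bounded. So the first term is $\lesssim\mathcal M(T)+T^{-10}$. By (1.1), the same bound holds on $[T,T+1]$ for the function $t\mapsto P\omega^{-1}u(t,x_0)$ and for its second derivative. It therefore holds for the first derivative too. Thus $\mathcal M(T)\gtrsim\varepsilon^2$, a contradiction. ∎

**Proof of Theorem 2(b).** A fixed small $\tau$-interval $[\tau_1,\tau_2]$ with $0<\tau_1<\tau_2\le1.1\tau_1$ is short. By (4.4), we may work there with $q_I$ in place of $q_\varepsilon$.

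By (6.2), every Schwartz function $\psi(y)$ is admissible. So (6.1) and (6.5) give
$$|\langle q_I(\tau)-q_I(\tau'),\psi\rangle|\lesssim|\tau-\tau'|^{1/2}+\varepsilon .$$
Along a subsequence, $q_\varepsilon(\tau)$ therefore converges weakly to some $q(\tau)$ for every $\tau>0$.

The part of $q_I$ with frequencies below $M$ converges pointwise and boundedly. By (6.2), the rest is $O(M^{-1/2})$ in $L^2_{\rm loc}$. With (6.1), this gives strong convergence in $L^3_{\rm loc}$. By (6.5), $q$ solves the equation in (1.4) for $\tau>0$.

Theorem 2(a) and a diagonal argument show that $q(\tau)\rightharpoonup q_*$ as $\tau\to0$. Summing (6.1) over geometrically shrinking intervals shows that $q\in L^\infty L^2\cap L^2_{\rm loc}([0,\infty);L^\infty)$. In this class, Duhamel's formula holds and Gronwall's inequality gives uniqueness. The solution of [T] belongs to the class, so it equals $q$, and the whole family converges. ∎

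## References

- [BO] I. V. Barashenkov, O. F. Oxtoby, *Wobbling kinks in φ⁴ theory*, Phys. Rev. E 80 (2009); arXiv:0907.3611.
- [CDKP] G. Chen, G. Y. Diebou, A. Kairzhan, F. Pusateri, *Global dynamics for the 1D quartic Klein–Gordon equation with an internal mode*, arXiv:2610.06456.
- [CLY] G. Chen, Y. Li, Z. Yang, *Asymptotic stability of moving kinks with an internal mode*, arXiv:2611.13279.
- [DLMF] *NIST Digital Library of Mathematical Functions*, Chapter 13.
- [DM] J.-M. Delort, N. Masmoudi, *Long-time dispersive estimates for perturbations of a kink solution of one-dimensional cubic wave equations*, Mem. Eur. Math. Soc. 1 (2022).
- [DZ] P. Deift, X. Zhou, *Perturbation theory for infinite-dimensional integrable systems on the line. A case study*, Acta Math. 188 (2002).
- [G] P. Germain, *A review on asymptotic stability of solitary waves in nonlinear dispersive problems in dimension one*, arXiv:2410.04508.
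- [HH] S. Hong, Y. Hong, *On the NLS approximation for the nonlinear Klein–Gordon equation*, arXiv:2208.11240.
- [HKV] B. Harrop-Griffiths, R. Killip, M. Vişan, *Sharp well-posedness for the cubic NLS and mKdV in $H^s(\mathbb R)$*, Forum Math. Pi 12 (2024).
- [KMM] M. Kowalczyk, Y. Martel, C. Muñoz, *Kink dynamics in the φ⁴ model: asymptotic stability for odd perturbations in the energy space*, J. Amer. Math. Soc. 30 (2017), 769–798.
- [LP] T. Léger, F. Pusateri, *Internal modes and radiation damping for quadratic Klein–Gordon in 3D*, arXiv:2112.13163.
- [LS] J. Lührmann, W. Schlag, *Asymptotic stability of the sine-Gordon kink under odd perturbations*, Duke Math. J. 172 (2023); arXiv:2106.09605.
- [MM] N. S. Manton, H. Merabet, *φ⁴ kinks: gradient flow and dynamics*, Nonlinearity 10 (1997).
- [S] J. Shatah, *Normal forms and quadratic nonlinear Klein–Gordon equations*, Comm. Pure Appl. Math. 38 (1985).
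- [T] Y. Tsutsumi, *L²-solutions for nonlinear Schrödinger equations and nonlinear groups*, Funkcial. Ekvac. 30 (1987).
- [ZS] V. E. Zakharov, A. B. Shabat, *Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media*, Soviet Phys. JETP 34 (1972).
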